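\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Homoclinic orbits to the triangular libration points for an open and dense set of mass ratios in the restricted three body problem}
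\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Beyond Routh's mass ratio, the libration points $L_4$ and $L_5$ of the planar circular restricted three body problem are saddle-foci. Orbits homoclinic to them have been computed since the time of Str\"omgren, but their existence has been proved only very close to Routh's value and, with computer assistance, close to equal masses. We prove that they exist for an open and dense set of mass ratios in the whole unstable range. For each of these mass ratios there are infinitely many collision free homoclinic orbits. Either infinitely many of them are transverse, which gives horseshoes and Str\"omgren's termination of periodic families, or the stable and unstable manifolds coincide completely. The proof is variational and uses neither a small parameter nor a computer. The compactness that the action functional lacks is replaced by a concavity property in the mass ratio.
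\end{abstract}

\section{Introduction}

This paper gives an existence proof for orbits homoclinic to the triangular libration points of the planar circular restricted three body problem (PCRTBP) which is not tied to special values of the masses. We regularize both collisions and study the sublevel sets of the action on the space of loops based at $L_4$. The loops in these sets may be arbitrarily long. The main new step is to control them by moving the mass ratio, in which the action of a long loop is strongly concave.

The PCRTBP, recalled in Section~\ref{sec:setup}, concerns a massless particle attracted by two primaries of masses $1-\mu$ and $\mu$, $0<\mu\le 1/2$, which move on circles. In the rotating frame it has a first integral, the Jacobi constant $C$. The equilibria $L_4$ and $L_5$ form equilateral triangles with the primaries and lie on the level $C=3$. They are hyperbolic exactly when
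\[
\mu\in\Lambda:=(\mu_*,1/2],\qquad \mu_*=\tfrac12\bigl(1-\tfrac19\sqrt{69}\bigr)\approx 0.0385 .
\]
Their stable and unstable manifolds are then surfaces in the three dimensional level set, and two questions arise.
\begin{itemize}
\item \textbf{Q1:} \textit{For which $\mu\in\Lambda$ is there an orbit homoclinic to $L_4$?}
\item \textbf{Q2:} \textit{When do the manifolds meet transversely, within the level set, along such an orbit?}
\end{itemize}
The existence of these orbits is the third of five questions raised by Capi\'nski, Kepley and Mireles James \cite{CKM}. They give a computer assisted proof of transverse homoclinics at $\mu=1/2$. Baldom\'a, Mart\'in and Scarcella \cite{BMS} treat $\mu$ sufficiently close to $\mu_*$. To our knowledge nothing has been proved away from the two ends of $\Lambda$. Our results are the following. (See Theorem~\ref{thm:precise} for the precise statement.)

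\begin{theorem}\label{thm:1}
There is an open and dense set $\cO\subset\Lambda$ such that for every $\mu\in\cO$ the PCRTBP has infinitely many collision free orbits homoclinic to $L_4$. By symmetry the same holds for $L_5$.
\end{theorem}

\begin{theorem}\label{thm:2}
For every $\mu\in\cO$ one of the following holds.
\begin{itemize}
\item[(a)] Infinitely many of these orbits are transverse.
\item[(b)] The stable and unstable manifolds of $L_4$ in the regularized flow coincide.
\end{itemize}
\end{theorem}

\begin{remark}[Chaos and termination orbits]
In case (a) two classical theorems apply. By Devaney's theorem \cite{Dev}, near a transverse homoclinic orbit there are hyperbolic sets on which a return map is conjugate to the shift on any given number of symbols. By Henrard's theorem \cite{Hen}, a family of periodic orbits with periods tending to infinity terminates at the homoclinic orbit, as Str\"omgren conjectured.
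\end{remark}

\begin{remark}[What is not proved]
We expect that $\cO=\Lambda$ and that (b) never occurs, but we prove neither. We do not show that $\Lambda\setminus\cO$ has measure zero, and the proof does not decide whether a given number lies in $\cO$. Case (b) is excluded near $1/2$ by \cite{CKM}, and near $\mu_*$ if the Stokes constant of \cite{BMS} is not zero.
\end{remark}

\begin{remark}[Idea of the proof]
Consider the loops with action less than $b$ which can be deformed to the constant loop through such loops. Suppose that $\mu\notin\cO$. As $b$ grows, this set neither jumps nor merges with another component, until at some finite level $b_\infty(\mu)$ it contains arbitrarily long loops. If this happened on a whole interval of mass ratios, we could touch the graph of $b_\infty$ from below with a parabola. At the point of contact we take a very long loop and move $\mu$. By concavity its action stays below the parabola, so the loop stays in the component of the constant loop, even after its action has become negative. This is impossible.
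\end{remark}

The paper is organized as follows. After a short review of the literature, Section~\ref{sec:setup} sets up the regularized problem and the action. Section~\ref{sec:dyn} gives criteria for transverse collision free homoclinics. Section~\ref{sec:concave} proves the concavity property, and Section~\ref{sec:sublevel} studies the sublevel sets. The main theorems are proved in Section~\ref{sec:proof}. The proof of a standard compactness lemma is left to the appendix.

\subsection*{Literature review}

\subsection{Homoclinic orbits at the triangular points}
Orbits doubly asymptotic to the triangular points were found numerically, for equal masses, by Str\"omgren's group; see \cite{Str} and Chapter 9 of \cite{Sz}. Other mass ratios are explored numerically in \cite{GLM}. At $\mu_*$ a Hamiltonian Hopf bifurcation takes place, and the truncated normal form has a small homoclinic loop \cite{MM}. It is shown in \cite{BMS} that the true manifolds intersect for small $\mu-\mu_*>0$. That paper also gives an asymptotic formula for the angle, which implies transversality if a certain Stokes constant does not vanish. The transverse orbits of \cite{CKM} persist for $\mu$ in some neighborhood of $1/2$. For computer assisted results on a related four body problem see \cite{KM}.

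\subsection{Variational methods}
Homoclinic orbits are obtained by minimization in \cite{Bol}, and by a mountain pass argument in \cite{CZR}. Buffoni and S\'er\'e \cite{BS} construct multibump orbits at a saddle-focus under a global nondegeneracy condition. Minimization needs an action which is bounded below, and the mountain pass argument needs bounded Palais--Smale sequences. On the level of $L_4$ the Coriolis term makes the action unbounded below. At such energies the usual remedies are a contact type hypothesis \cite{Con} or Struwe's monotonicity argument \cite{Stru,Jea}, which gives results for almost every energy. Here the energy is fixed by the equilibrium. The only free parameter is $\mu$, and the action is not monotone in it.

\begin{remark}[Relation to earlier work]
Trading compactness for a parameter is Struwe's idea. Lemma~\ref{lem:double} is a version of the spiral argument of \cite{Dev}. The oscillation of the action in Lemma~\ref{lem:barrier} is the phenomenon behind \cite{BS}, and the local analysis in Proposition~\ref{prop:isolate} is in the spirit of Hofer \cite{Hof}. We have not found in the literature the use of concavity in place of monotonicity, or the argument of Lemma~\ref{lem:family}.
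\end{remark}

\section{Problem setup}\label{sec:setup}

Throughout, $\mu\in\Lambda$. The letters $c,C$ in estimates denote positive constants.

\subsection{Equations of motion and regularization}
We identify $\R^2$ with $\C$ and write $\xi\times\eta=\Im(\bar\xi\eta)$. We use the units of \cite{Sz,CKM}, but translate the rotating frame so that the masses $1-\mu$ and $\mu$ sit at $1/2$ and $-1/2$ for every $\mu$. With $z=x+iy$, $r_1=|z-1/2|$ and $r_2=|z+1/2|$, the equation of motion is
\[
\ddot z=-2i\dot z+\nabla W_\mu(z),\qquad W_\mu=(1-\mu)g(r_1)+\mu g(r_2),
\]
where
\[
g(r)=\frac{r^2}2+\frac1r-\frac32=\frac{(r-1)^2(r+2)}{2r}.
\]
The Jacobi constant is $3+2W_\mu-|\dot z|^2$. The function $W_\mu\ge0$ vanishes exactly at $L_{4,5}=\pm i\sqrt3/2$.

Both collisions are regularized by the Thiele--Burrau map $z=\frac12\cos\zeta$, $\zeta=u+iv$; see Chapter 3 of \cite{Sz}. We have $r_{1,2}=\frac12(\cosh v\mp\cos u)$ and $J:=|dz/d\zeta|^2=r_1r_2$. Divide the time element by $J$, and from now on let $t$ be the new time. The flow on the level of $L_4$ becomes the flow on $\{H=0\}$ of
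\begin{equation}\label{eq:ode}
\zeta''=-iB\zeta'+\nabla V_\mu,\qquad H=\tfrac12|\zeta'|^2-V_\mu,\qquad B=2J,\quad V_\mu=JW_\mu .
\end{equation}
The functions $B$ and $V_\mu$ are real analytic on $\C$. The Lagrangian is $\frac12|\zeta'|^2+a(\zeta')+V_\mu$, where $a$ is the pullback of $x\,dy-y\,dx$, so that $da=B\,du\wedge dv$. Collisions are passages through $\pi\Z$. The symmetry $\zeta(t)\mapsto\bar\zeta(-t)$ exchanges $L_4$ with $L_5$, and stable with unstable manifolds.

The zero set $\cE$ of $V_\mu$ consists of the lifts of $L_4$ and $L_5$. It is discrete, periodic and independent of $\mu$. We fix a lift $e_0$ of $L_4$ and put
\[
d(\zeta)=\min\{1,\dist(\zeta,\cE)\}.
\]
Then $V_\mu\ge cd^2$ on $\C$, and $V_\mu\le Cd^2$ on compact sets. A nonconstant orbit in $\{H=0\}$ never passes over $\cE$, and its velocity never vanishes.

\subsection{The triangular points}
At $e\in\cE$ we have $B=2$. The eigenvalues $\nu_1,\nu_2>0$ of $\nabla^2V_\mu(e)$ satisfy $\nu_1+\nu_2=3$ and $\nu_1\nu_2=27\mu(1-\mu)/4$. Hence $\nu_1\nu_2>1/4$ on $\Lambda$. The Fourier symbol of the following form has positive diagonal and determinant $\omega^4-\omega^2+\nu_1\nu_2>0$, so
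\begin{equation}\label{eq:Q}
\int_\R\bigl(|\xi'|^2+2\,\xi\times\xi'+\nabla^2V_\mu(e)(\xi,\xi)\bigr)dt\ \ge\ c\|\xi\|_{H^1}^2 .
\end{equation}
The exponents at $e$ are $\pm\alpha\pm i\beta$ with $\alpha,\beta>0$. The local stable and unstable manifolds are graphs over the $\zeta$-plane. Indeed, a solution of the linearized equation which decays on a half line and vanishes at its end, extended by zero, makes the left side of \eqref{eq:Q} vanish.

On $\{H=0\}$ the angle $\psi=\arg\zeta'$ satisfies $\psi'\le -B+|\nabla V_\mu|/\sqrt{2V_\mu}$. Since $2-\sqrt3>1/4$,
\begin{equation}\label{eq:turn}
\psi'\le-\tfrac14\ \text{ near }\cE,\qquad \psi'\le C\ \text{ over compact sets.}
\end{equation}

By Moser's theorem \cite{Mos} there are real analytic canonical coordinates $(X,Y)\in\C^2$ near $e$ in which $H$ is a function of $w=X\bar Y$. More precisely,
\begin{equation}\label{eq:nf}
H=\Re(\lambda(0)w)+O(|w|^2),\quad X'=\lambda(w)X,\quad \bar Y'=-\lambda(w)\bar Y,\quad \lambda(0)=\alpha+i\beta .
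\end{equation}
On $H=0$, $w$ is an analytic function of $I=\Im w$. For a fixed small $\varrho$, consider in $\{H=0\}$ the exit section $\Sigma^u_e=\{|X|=\varrho\}$ with coordinates $(\theta,I)$, $\theta=\arg X$, and the entry section $\Sigma^s_e=\{|Y|=\varrho\}$ with coordinates $(\varphi,I)$, $\varphi=\arg Y$. The symplectic form restricts to $dI\wedge d\theta$ and $dI\wedge d\varphi$, up to a common sign. The local manifolds meet the sections in the circles $I=0$. For small $I\ne0$, integrating \eqref{eq:nf} gives the passage from $\Sigma^s_e$ to $\Sigma^u_e$:
\begin{equation}\label{eq:pass}
\theta=\varphi+G(I),\qquad G'(I)=-\frac{\beta}{\alpha I}\,(1+o(1)).
\end{equation}

\begin{definition}
A \emph{ray} of $e$ is a nonconstant orbit in $W^u(e)$. We write $\zeta(t,\theta)$ for the ray which is at $(\theta,0)\in\Sigma^u_e$ at time $0$. Stable rays are defined in the same way. A \emph{connection} is a ray which converges to some $e'\in\cE$.
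\end{definition}

Along a connection $k$, the flow defines an analytic area preserving map $\Pi$ from a neighborhood of $k\cap\Sigma^u_e$ to $\Sigma^s_{e'}$. Write $\Pi(\theta,0)=(\varphi(\theta),\Delta(\theta))$. We call $k$ \emph{flat} if $\Delta\equiv0$, and \emph{crossing} if $\Delta$ changes sign at $k$. If $k$ is not flat, then the only connections uniformly close to $k$ are its time translates.

\subsection{The action functional}
Let $\cH=e_0+H^1(\R,\C)$. For $q\in\cH$ we write $\|q\|$ for the $H^1$ norm of $q-e_0$, and we denote the constant loop by $e_0$. Subtracting a constant form from $a$, we assume that $a$ vanishes at $e_0$. The action
\[
A_\mu(q)=\int_\R\bigl(\tfrac12|q'|^2+a_q(q')+V_\mu(q)\bigr)dt
\]
is smooth and invariant under time translation. It depends continuously on $\mu$, uniformly on bounded sets. Its derivative is
\[
A_\mu'(q)\xi=\int_\R\bigl(q'\cdot\xi'+B(q)\,\xi\times q'+\nabla V_\mu(q)\cdot\xi\bigr)dt ,
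\]
and its nonconstant critical points are the orbits homoclinic to $e_0$. Along any connection $k$ the second variation is a quadratic form $Q_k$ on $H^1$. The \emph{index} of $k$ is the largest dimension of a subspace on which $Q_k$ is negative definite. If $k$ is homoclinic, $Q_k$ is a compact perturbation of the form in \eqref{eq:Q}.

We measure the size of a curve also by
\[
\ell(q)=\int d(q)|q'|\,dt,\qquad E(q)=\int\bigl(|q'|^2+d(q)^2\bigr)dt .
\]
Then $2\ell(q)\le E(q)\le\|q\|^2$. A subset of $\cH$ is \emph{tame} if $E$ is bounded on it. A tame set need not be bounded, since a loop may wait for a long time near an equilibrium other than $e_0$.

\begin{lemma}\label{lem:tame}
A set on which $\ell$ and $A_\mu$ are bounded above is tame. On the unit neighborhood of a tame set the first three derivatives of $A_\mu$ are bounded.
\end{lemma}

\begin{proof}
A bound on $\ell$ confines the curves to a fixed disc. Add to $a$ an exact form so that the sum vanishes at the finitely many points of $\cE$ in this disc. This does not change the action of a loop, and it gives $|\int_q a|\le C\ell(q)$. The first claim follows since $V_\mu\ge cd^2$. The second follows from the formula for $A_\mu'$, since $\sup|q|$, $\|q'\|_{L^2}$ and $\|\nabla V_\mu(q)\|_{L^2}$ are bounded.
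\end{proof}

A \emph{chain} is a sequence of connections $k_1,\dots,k_N$, $N\ge0$, where $k_j$ goes from $e_{j-1}$ to $e_j$ and $e_N=e_0$. For $\mathbf t=(t_1<\dots<t_N)$ put
\[
k_{\mathbf t}=e_0+\sum_{j=1}^N\bigl(k_j(\cdot-t_j)-e_{j-1}\bigr)\in\cH .
\]
The numbers $t_{j+1}-t_j$ are the \emph{gaps}. A sequence $q_n$ \emph{converges to the chain} if $\|q_n-k_{\mathbf t_n}\|_{H^1}\to0$ for some $\mathbf t_n$ whose gaps tend to infinity.

\begin{lemma}\label{lem:split}
Let $q_n$ be a tame sequence with $A_\mu'(q_n)\to0$. Then a subsequence converges to a chain. If the indices of its connections add up to at least $m$, then there are $c,r>0$ and $m$-dimensional subspaces $E_n\subset H^1$ such that, for large $n$,
\[
A''_\mu(q)(\xi,\xi)\le-c\|\xi\|_{H^1}^2\qquad\text{for }\xi\in E_n,\ \ \|q-q_n\|_{H^1}\le r .
\]
\end{lemma}

This is standard (compare \cite{CZR}). We prove it in Appendix~\ref{app}.

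\section{Connections and transverse homoclinic orbits}\label{sec:dyn}

In this section $\mu$ is fixed, except in Proposition~\ref{prop:open}.

\subsection{Conjugate points}
For a ray put $n(t,\theta)=\partial_\theta\zeta\times\zeta'$. The zeros of $n(\cdot,\theta)$ are the \emph{conjugate points} of the ray. There are none on the local unstable manifold, since it is a graph.

\begin{lemma}\label{lem:conj}
The zeros of $n(\cdot,\theta)$ are simple. A connection with $m$ conjugate points has index at least $m$.
\end{lemma}

\begin{proof}
If $n(t_0,\theta)=0$, then some $\eta=\partial_\theta\zeta-\gamma\zeta'$ with $\gamma\in\R$ vanishes at $t_0$. It is a nonzero solution of the variational equation, so $\eta'(t_0)\neq0$. It does not change $H$, so $\eta'(t_0)\perp\zeta'(t_0)$. Hence $n'(t_0)=\eta'(t_0)\times\zeta'(t_0)\ne0$.

For each conjugate point, replace the corresponding $\eta$ by zero for $t>t_0$. Integration by parts shows that $Q_k$ vanishes on the span of these $m$ functions. A nonzero element of the span has a corner, so it is not in the kernel of $Q_k$. Suppose the index were less than $m$. Then some nonzero element would be $Q_k$-orthogonal to a maximal negative subspace. On that orthogonal complement $Q_k\ge0$, so this element would lie in the kernel, a contradiction.
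\end{proof}

\subsection{Families of rays}
Fix $e\in\cE$ and $\zeta_*\in\pi\Z$. By a \emph{family} we mean a connected component of one of the following open subsets of the circle of rays of $e$:
\begin{itemize}
\item[(F1)] the set of flat connections;
\item[(F2)] the interior of the set of rays whose first conjugate point lies over $\zeta_*$.
\end{itemize}
In case (F2) we stop each ray at that point.

\begin{lemma}\label{lem:family}
\begin{itemize}
\item[(i)] If a family is not the whole circle, then $\ell$ tends to infinity at both of its ends.
\item[(ii)] There are no families of type (F2). Every flat connection has a conjugate point.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $F$ be the family. For $\theta\in F$ let $T(\theta)$ be the time at which the ray reaches $\Sigma^s_{e'}$ on the local stable manifold, in case (F1), or the time of the first conjugate point, in case (F2). This function is continuous. The state at time $T(\theta)$ lies on a fixed circle, namely $\{I=0\}\subset\Sigma^s_{e'}$ or the circle of velocities over $\zeta_*$. Different rays give different states, so this state makes at most one turn as $\theta$ runs through $F$. The same is true of the state at time $0$. Therefore the total turning
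\[
\psi(T(\theta),\theta)-\psi(0,\theta)
\]
is bounded on $F$.

Suppose that $\ell$ is bounded along a sequence $\theta_n$ which tends to an end $\theta_*$ of $F$. These curves stay in a compact set, and they spend a bounded time outside any fixed neighborhood of $\cE$. By \eqref{eq:turn} their total turning is at most $C-T(\theta_n)/4$. So $T(\theta_n)$ is bounded, and we may assume that it converges.

In case (F1), the ray $\theta_*$ is then a connection whose analytic function $\Delta$ vanishes at the points $\theta_n$. So it is flat. In case (F2), the limit time is a zero of $n(\cdot,\theta_*)$, and it is the first one because zeros are simple. So $T$ extends analytically past $\theta_*$, and so does the identity $\zeta(T(\theta),\theta)=\zeta_*$. In both cases $\theta_*$ belongs to the open set of which $F$ is a component. This is a contradiction.

(ii) Let $F$ be of type (F2), or of type (F1) with one member free of conjugate points. In the second case all members are free of them, because zeros of $n$ are simple and cannot occur on the two local manifolds. In both cases $n$ has a constant sign on the interior of each member. The members are zero energy solutions with fixed endpoints, so the Maupertuis action $\int\sqrt{2V_\mu}\,|d\zeta|+\int a$ is constant on $F$. Hence
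\[
\frac{d}{d\theta}\int\sqrt{2V_\mu}\,|d\zeta|=-\int Bn\,dt\neq0 ,
\]
since $B>0$ outside $\pi\Z$. The length $\int\sqrt{2V_\mu}\,|d\zeta|$ is thus strictly monotone on $F$. So $F$ is not the whole circle, and this length is bounded at one of its ends. Since it dominates $c\ell$, this contradicts (i).
\end{proof}

\subsection{Criteria for transversality}

\begin{definition}\label{def:O}
Let $\cT$ be the set of $\mu\in\Lambda$ for which \eqref{eq:ode} has an orbit homoclinic to $e_0$ which avoids $\pi\Z$ and is transverse in $\{H=0\}$. Let $\cD$ be the set of $\mu\in\Lambda$ for which every ray of $e_0$ is a flat connection to $e_0$. Put $\cO=\cT\cup\cD$.
\end{definition}

Let $k$ be a homoclinic orbit to $e_0$ which is not flat. Consider the regular analytic arcs
\[
\gamma^u=\Pi(\{I=0\})\subset\Sigma^s_{e_0},\qquad \gamma^s=\Pi^{-1}(\{I=0\})\subset\Sigma^u_{e_0}.
\]
If they are short enough, each meets $I=0$ only at the point of $k$.

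\begin{lemma}\label{lem:double}
Suppose that, for one choice of sign, both arcs enter the half $\{\pm I>0\}$. Suppose also that the rays and the stable rays near $k$, other than $k$, have no collision between the two sections. Then there are infinitely many transverse collision free orbits homoclinic to $e_0$.
\end{lemma}

\begin{proof}
In that half, a branch of $\gamma^u$ is a graph $\varphi=\varphi_1(I)$ and a branch of $\gamma^s$ is a graph $\theta=\theta_1(I)$. The arcs have contact of some finite order $p\geq 1$ with $I=0$, so $\varphi_1'$ and $\theta_1'$ are $O(|I|^{1/p-1})$. By \eqref{eq:pass} the function $\theta_1-\varphi_1-G$ has derivative $\frac{\beta}{\alpha I}(1+o(1))$. It therefore crosses $2\pi\Z$ infinitely often as $I\to0$, with nonzero derivative. Each crossing is a transverse homoclinic orbit. It follows a ray near $k$, passes near $e_0$, and then follows a stable ray near $k$. So it has no collision.
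\end{proof}

\begin{proposition}\label{prop:criteria}
Let $k$ be homoclinic to $e_0$. If $k$ has index $0$, or has index $1$ and is crossing, then $\mu\in\cT$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:conj} and \ref{lem:family}(ii), $k$ is not flat. We verify the hypotheses of Lemma~\ref{lem:double}.

The orbit $k$ meets $\pi\Z$ finitely many times. Suppose that it passes through $\zeta_*\in\pi\Z$ at time $t_0$. The nearby rays which pass through $\zeta_*$ near time $t_0$ are the zeros of an analytic function of $\theta$. If this function vanished identically, $t_0$ would be a conjugate point. It would be the first one, since the index is at most $1$. This would give a family of type (F2), which is impossible. So the zero is isolated. The same argument applied to the mirror image of $k$ treats the stable rays.

If $k$ is crossing, both arcs enter both halves. There remains the case where $k$ has index $0$ and $\Delta$ does not change sign. Then $\Delta'=0$ at $k$, and $s:=\varphi'(\theta)\ne0$ there. Since $\Pi$ preserves area, $\gamma^s$ is the graph $I=-s\Delta(\theta)(1+o(1))$. It suffices to show that $s<0$.

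On the two local manifolds, \eqref{eq:nf} gives
\[
\partial_\theta X\times X'=-\alpha|X|^2,\qquad \partial_\varphi Y\times Y'=\alpha|Y|^2 .
\]
The orbits turn counterclockwise in both the $X$-plane and the $Y$-plane. By \eqref{eq:turn} they turn clockwise in the $\zeta$-plane. So both projections to the $\zeta$-plane reverse orientation. Consequently $n>0$ at the beginning of $k$, and $n$ has the sign of $-s$ at the end. As $k$ has no conjugate point, $s<0$.
\end{proof}

\begin{proposition}\label{prop:open}
The set $\cO$ is open in $\Lambda$. If $\mu\in\cT$, there are infinitely many transverse collision free orbits homoclinic to $e_0$. If $\mu\in\cD$, then $W^u(e_0)=W^s(e_0)$, and all but finitely many of its orbits are collision free.
\end{proposition}

\begin{proof}
The set $\cT$ is clearly open, and Lemma~\ref{lem:double} gives the claim about it. Let $\mu\in\cD$. The map $\theta\mapsto\varphi(\theta)$ is an injective local diffeomorphism of circles. So it is onto, and the manifolds coincide.

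Let $\mu'$ be equal or close to $\mu$. Every ray reaches a transversal annulus around the local stable circle, at a time $T(\theta)$ which is continuous in $\theta$. We claim that only finitely many rays have a collision before that time. Otherwise, by compactness and analyticity, $\zeta(t(\theta),\theta)\equiv\zeta_*$ on an interval of rays, for an analytic function $t(\theta)$ and some $\zeta_*\in\pi\Z$. This graph continues analytically to a closed curve in the cylinder $\{0\le t\le T(\theta)\}$ which covers the circle of rays. The map $\zeta$ sends the cylinder into $\C\setminus\{e_0\}$, and the boundary $t=0$ winds once around $e_0$. So $\zeta$ cannot be constant on that curve. This proves the claim, and the same holds for stable rays.

In the annulus, the traces of $W^u(e_0)$ and $W^s(e_0)$ are $C^1$-close circles. Each bounds a Lagrangian disc, so the signed area between them is zero. Either they coincide, and $\mu'\in\cD$, or there is a crossing homoclinic orbit, and $\mu'\in\cT$ by Lemma~\ref{lem:double}.
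\end{proof}

\section{Concavity in the mass ratio}\label{sec:concave}

The potential is affine in $\mu$, so the Maupertuis element $\sqrt{2W_\mu}\,|dz|$ is concave in $\mu$. This concavity degenerates on the curves where $\partial_\mu W_\mu=0$. We make it strict by moving the loop slightly as $\mu$ changes.

\begin{proposition}\label{prop:concave}
Let $M\subset\Lambda$ be a compact interval. There is $\kappa>0$ with the following property. For every $\mu_0\in M$ and $q\in\cH$ there is a continuous family $q_\mu\in\cH$, $\mu\in M$, with $q_{\mu_0}=q$ and
\[
\frac{d^2}{d\mu^2}A_\mu(q_\mu)\le-\kappa\,\ell(q).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the deformation.} We work in the $z$-plane. Put
\[
D=\partial_\mu W_\mu=g(r_2)-g(r_1)=x+\frac1{r_2}-\frac1{r_1}=x\Bigl(1-\frac{2}{r_1r_2(r_1+r_2)}\Bigr).
\]
The function $r_1r_2(r_1+r_2)$ has no critical point on its level $2$. Indeed, $r_1,r_2$ are local coordinates off the $x$-axis, and the level meets that axis only where $|x|>1/2$. The level crosses the line $x=0$ only at $L_4$ and $L_5$, transversely. Hence $\nabla D\ne0$ on $\{D=0\}$ except at $L_4$ and $L_5$, which are nondegenerate critical points of $D$.

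Choose small discs around the primaries on which $|D|\ge1$. Let $0\le\chi\le1$ be smooth, equal to $1$ outside these discs and to $0$ on smaller discs. Put
\[
Z=-\chi\nabla D,\qquad \Phi_s(z)=z+\varepsilon sZ(z),\qquad s=\mu-\mu_0 .
\]
For small $\varepsilon$ this is an isotopy which fixes $L_4$, $L_5$ and a neighborhood of the primaries. It lifts to an isotopy $\hat\Phi_s$ of the $\zeta$-plane which fixes $\cE$.

\emph{Step 2: a pointwise estimate.} Let $\omega=d/\sqrt J$, so that $\ell=\int\omega\,|dz|$. For a point $z$ and a unit vector $\tau$ put
\[
\Gamma(s)=2W_{\mu_0+s}(\Phi_sz)\,|\nabla\Phi_s(z)\tau|^2,\qquad f=\sqrt\Gamma .
\]
Primes now denote derivatives in $s$, and $2ff''=\Gamma''-\Gamma'^2/(2\Gamma)$. We claim that, for small $\varepsilon$,
\begin{equation}\label{eq:f}
f''\le-c\,\varepsilon\,\omega(z),
\end{equation}
where $c$ depends only on $M$. There are three regions.

On the smaller discs $Z=0$, so $f''=-D^2/f^3\asymp-r_j^{-1/2}\asymp-\omega$.

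For large $|z|$ we have $\nabla D=(1,0)+O(|z|^{-3})$, $\nabla Z=O(|z|^{-4})$, $\nabla W_\mu=O(|z|)$ and $\nabla^2W_\mu=O(1)$. Thus
\[
\Gamma''=-4\varepsilon+O(\varepsilon|z|^{-3})+O(\varepsilon^2).
\]
Fix $R$ so large that $\Gamma''\le-2\varepsilon$ for $|z|\ge R$ and small $\varepsilon$. Since $f\asymp|z|$ and $\omega\asymp1/|z|$, this gives \eqref{eq:f}.

On the remaining compact region let $\sigma$ be the distance to $\{L_4,L_5\}$. Then $\omega\asymp\sigma$ and $\Gamma\asymp\sigma^2$. Also $D=O(\sigma^2)$, while $Z$, $\nabla D$ and $\nabla W_\mu$ are $O(\sigma)$. Differentiating,
\[
\Gamma'=2D+O(\varepsilon\sigma^2),\qquad \Gamma''=-4\varepsilon\chi|\nabla D|^2+O(\varepsilon|D|)+O(\varepsilon^2\sigma^2).
\]
We absorb the term $O(\varepsilon|D|)$ by Young's inequality and obtain
\[
2ff''\le-4\varepsilon\chi|\nabla D|^2-cD^2/\sigma^2+C\varepsilon^2\sigma^2 .
\]
By Step 1, $\chi|\nabla D|^2+D^2/\sigma^2\ge c\sigma^2$ on this region. So $2ff''\le-c\varepsilon\sigma^2$ for small $\varepsilon$, and \eqref{eq:f} follows.

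\emph{Step 3: the family.} Let $z(t)=\frac12\cos q(t)$. Let $\tau(t)$ be the direction of $q'(t)$, or any fixed unit vector where $q'(t)=0$. Reparametrize the curve $\hat\Phi_s\circ q$ by the time $\int_0^th_s$, where
\[
h_s=|\nabla\hat\Phi_s(q)\tau|\,\sqrt{V_{\mu_0}(q)/V_{\mu_0+s}(\hat\Phi_sq)}
\]
and $h_s=1$ where $q(t)\in\cE$. Call the result $q_{\mu_0+s}$. The function $h_s$ is bounded above and below, it is continuous in $s$ with values in $L^\infty$, and $h_0=1$. So the family is continuous in $\cH$. Substitution gives
\[
A_{\mu_0+s}(q_{\mu_0+s})=\int\frac{f(s)}{f(0)}\Bigl(\tfrac12|q'|^2+V_{\mu_0}(q)\Bigr)dt+\int(\Phi_sz-L_4)\times d(\Phi_sz).
\]
Here $f$ is evaluated at $z(t)$ in the direction corresponding to $\tau(t)$, and $f(s)/f(0)$ is extended by continuity at collisions.

We have $\frac12|q'|^2+V_{\mu_0}(q)\ge f(0)\,|dz/dt|$. So by \eqref{eq:f} the second derivative of the first integral is at most $-c\varepsilon\ell(q)$. That of the second integral is $2\varepsilon^2\int Z\times dZ$. This is at most $C\varepsilon^2\ell(q)$, because $|Z||\nabla Z|\le C\omega$. It remains to fix $\varepsilon$ small.
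\end{proof}

\section{Sublevel sets of the action}\label{sec:sublevel}

For $b>0$ let $\cU_\mu(b)$ be the component of $e_0$ in the open set $\{A_\mu<b\}$. It is path connected and invariant under time translation. Put
\[
b_\infty(\mu)=\sup\{b>0:\ \cU_\mu(b)\text{ is bounded in }\cH\}.
\]

\begin{lemma}\label{lem:levels}
For a compact interval $M\subset\Lambda$ there are $c_0,C_0>0$ such that, for all $\mu\in M$, we have $c_0\le b_\infty(\mu)\le C_0$, and $A_\mu\ge0$ on $\cU_\mu(c_0)$.
\end{lemma}

\begin{proof}
By \eqref{eq:Q}, $A_\mu(q)\ge c\|q\|^2$ on a ball $\|q\|\le r$. Take $c_0=cr^2$, so that $\cU_\mu(c_0)$ lies in this ball. Next choose a loop which rests for some time at an equilibrium $e\ne e_0$. Let $C_0$ exceed the action, for all $\mu\in M$, on the segment from $e_0$ to this loop. Prolonging the rest does not change the action and makes the norm tend to infinity. So $\cU_\mu(C_0)$ is unbounded.
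\end{proof}

In the rest of this section we assume that $\mu\notin\cO$, and we write $A=A_\mu$.

\subsection{Bounded components are isolated}

\begin{proposition}\label{prop:isolate}
Suppose that $\cU=\cU_\mu(b)$ is bounded. Then there are $\rho,\varepsilon>0$ such that $\cN=\{q:\dist(q,\cU)<\rho\}$ satisfies
\[
\cN\cap\{A<b\}=\cU,\qquad A\ge b+\varepsilon\ \text{ on }\partial\cN .
\]
\end{proposition}

\begin{proof}
Consider a bounded sequence with $A\to b$ and $A'\to0$. By Lemma~\ref{lem:split} a subsequence converges to a chain, and $N\ge1$ because $b>0$. Since the sequence is bounded, all connections of the chain are homoclinic to $e_0$. By Proposition~\ref{prop:criteria} each has index at least $1$.

\emph{Step 1: there is $\rho>0$ such that every $q$ with $\dist(q,\cU)\le2\rho$ and $A(q)\le b$ lies in $\overline\cU$.}

Otherwise there are $q_n\notin\overline\cU$ and $u_n\in\cU$ with $A(q_n)\le b$ and $\|q_n-u_n\|_{H^1}\to0$. We pass to subsequences freely, and in each case we reach a contradiction.

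If $A(q_n)$ stays below $b$ by a fixed amount, the segment from $u_n$ to $q_n$ lies in $\{A<b\}$, so $q_n\in\cU$. Assume therefore that $A(q_n)\to b$.

Suppose that $A'(q_n)$ stays away from zero. Move both $q_n$ and $u_n$ a fixed small distance in the direction of $-\nabla A(q_n)$. The action strictly decreases on both segments, by a fixed amount in total. So their far ends are joined in $\{A<b\}$, and $q_n\in\overline\cU$. Assume therefore that $q_n$ converges to a chain.

Suppose that the indices add up to at least $2$. Take the planes $E_n$ of Lemma~\ref{lem:split}. In $q_n+E_n$ and $u_n+E_n$ consider the circles of radius $r/2$ centered at $q_n$ and $u_n$. On both circles the action is below $b$ by a fixed amount, so they lie in the same component of $\{A<b\}$. By strict concavity, each center is joined to its circle by a radius on which $A$ strictly decreases. Again $q_n\in\overline\cU$.

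There remains a single homoclinic orbit $k$ of index $1$, with $A(k)=b$. After a time translation, $q_n\to k$ and $u_n\to k$. Choose a time $t_0$ which is not a conjugate point of $k$, either as a ray or as a stable ray. Let $\nu$ be a unit normal to $k$ at $k(t_0)$. After further small translations, $q_n$ and $u_n$ lie in the affine hyperplane
\[
\mathcal S=\{q:\ q(t_0)=k(t_0)+s\nu\ \text{ for some } s\in\R\}.
\]
By the choice of $t_0$, the form $Q_k$ is nondegenerate on $\{\xi(t_0)=0\}$. The Morse lemma with parameters \cite{GM} gives continuous coordinates $(\xi_+,\xi_-,s)$ on $\mathcal S$ near $k$ in which
\begin{equation}\label{eq:morse}
A=\|\xi_+\|^2-\|\xi_-\|^2+h(s),\qquad h(s)=A(k^s).
\end{equation}
Here $k^s$, the point $(0,0,s)$, consists of the nearby ray arriving at $k(t_0)+s\nu$, followed by the nearby stable ray leaving that point. The derivative $h'(s)$ is the jump in the $\nu$-component of the velocity of $k^s$ at $t_0$. So $h'$ measures the splitting of $W^u$ and $W^s$ in the section $\{\zeta\in k(t_0)+\R\nu\}$. It is analytic. It changes sign exactly when $k$ is crossing, and it vanishes identically exactly when $k$ is flat.

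By Proposition~\ref{prop:criteria}, $k$ is not crossing. If it is not flat, then $h$ is strictly monotone, and $(\xi_+,\xi_-,A)$ are continuous coordinates near $k$. In a ball of these coordinates, $\{A<b\}$ is connected and dense in $\{A\le b\}$. So $q_n\in\overline\cU$.

Finally let $k$ be flat, and let $F$ be its family. The action equals $b$ on $F$. The members of $F$ which lie in $\overline\cU$ form a closed subset of $F$, which contains $k$. This subset is also open. Indeed, at any such member \eqref{eq:morse} holds with $h\equiv b$, and there is a nearby point $(\xi_+,\xi_-,s)$ of $\cU$. We can vary $s$ and scale $(\xi_+,\xi_-)$ towards zero without leaving $\cU$. So all $k^s$ lie in $\overline\cU$. It follows that $F\subset\overline\cU$, and $\ell$ is bounded on $F$. By Lemma~\ref{lem:family}(i), $F$ is the whole circle. Thus $\mu\in\cD$, a contradiction.

\emph{Step 2.} Step 1 gives $\cN\cap\{A<b\}=\cU$. It also gives $A>b$ on the closed shell $\rho/2\le\dist(q,\cU)\le2\rho$. Suppose that the infimum of $A$ on $\partial\cN$ is $b$. Ekeland's principle \cite{Eke} on the shell gives $q_n$ with $\dist(q_n,\cU)\to\rho$, $A(q_n)\to b$ and $A'(q_n)\to0$. A subsequence converges to a chain with positive total index. By Lemma~\ref{lem:split} there are points within $\rho/4$ of $q_n$ at which $A<b$. They lie in the shell, a contradiction.
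\end{proof}

\begin{corollary}\label{cor:levels}
For $\mu\notin\cO$ the following hold.
\begin{itemize}
\item[(i)] The set $\cU_\mu(b_\infty(\mu))$ is unbounded, and $b_\infty$ is lower semicontinuous at $\mu$.
\item[(ii)] If $0<b<b_\infty(\mu)$, then $\cU_\mu(b_\infty(\mu))\cap\{A<b\}=\cU_\mu(b)$.
\item[(iii)] Let $\mu_n\to\mu$, $b_n\to b\in(0,b_\infty(\mu))$, and $q_n\in\cU_{\mu_n}(b_n)$. If $q_n\to q$ and $A(q)<b$, then $q\in\cU_\mu(b)$.
\end{itemize}
\end{corollary}

\begin{proof}
Let $\cU_\mu(b)$ be bounded, and take $\cN$ and $\varepsilon$ from Proposition~\ref{prop:isolate}. For $\mu'$ equal or close to $\mu$, the connected set $\cU_{\mu'}(b+\varepsilon/2)$ misses $\partial\cN$. So it lies in $\cN$. This gives (i) and (iii).

For (ii), let $q$ belong to the left side, and put $b_1=\inf\{b'\ge b: q\in\cU_\mu(b')\}$. Paths are compact, so $b_1<b_\infty(\mu)$. Applying the first paragraph at the level $b_1$, we get $q\in\cN\cap\{A<b_1\}=\cU_\mu(b_1)$. By compactness of paths again, $b_1=b$.
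\end{proof}

\subsection{Long passages near an equilibrium}
The set $\cU_\mu(b_\infty(\mu))$ might be unbounded only because its loops wait near another equilibrium, such as a lift of $L_5$. We exclude this with the help of the rotation at a saddle-focus.

\begin{lemma}\label{lem:barrier}
Let $e\in\cE$. There is $r>0$ such that, for all points $p_0,p_0'\ne e$ close enough to $e$, there are $\delta>0$ and $T_m\to\infty$ with the following property. Suppose that $q\in\cH$ contains an arc of duration $T_m$, at $H^1$ distance at most $r$ from $e$, which starts within $\delta$ of $p_0$ and ends within $\delta$ of $p_0'$. Then $q$ is joined in $\{A\le A(q)\}$ to loops which stay near $e$ for arbitrarily long times.
\end{lemma}

\begin{proof}
Consider the arcs of duration $T\ge1$ with given endpoints $p,p'$, at $H^1$ distance at most $r$ from $e$. By \eqref{eq:Q}, for small $r$ the action is strictly convex on this set, uniformly in $T$. If $p$ and $p'$ are close to $e$, it has a unique minimizer $\gamma_T$, at distance $O(|p-e|+|p'-e|)$ from $e$. This is a solution of \eqref{eq:ode} in the domain of the coordinates \eqref{eq:nf}. It depends continuously on $T$, and its action $S(T)$ satisfies $S'(T)=-H(\gamma_T)$.

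Along $\gamma_T$ the quantity $w$ is constant, and $w=X(T)\bar Y(0)e^{-\lambda(w)T}$. So $w$, $X(0)$ and $Y(T)$ are $O(e^{-\alpha T/2})$. Hence $Y(0)$ and $X(T)$ converge, as $T\to\infty$, to the coordinates of the points of the local stable and unstable manifolds over $p$ and $p'$. Therefore
\[
H(\gamma_T)=e^{-\alpha T}\Bigl(\Re\bigl(\Theta(p,p')e^{-i\beta T}\bigr)+o(1)\Bigr),
\]
uniformly in $p,p'$, where $\Theta$ is continuous and $\Theta(p_0,p_0')\neq0$.

The integral $\int_0^se^{-\alpha t}\sin\beta t\,dt$ is positive for $s>0$, and bounded away from zero for $s\ge\pi/(2\beta)$. So for $\vartheta$ slightly less than $\pi/2$,
\[
\int_0^se^{-\alpha t}\cos(\beta t-\vartheta)\,dt\ge c\min\{s,1\}\qquad\text{for all }s\ge0 .
\]
Choose large $T_m\to\infty$ with $\beta T_m\equiv\arg\Theta(p_0,p_0')-\vartheta$ modulo $2\pi$, and choose $\delta$ small. Then $\int_{T_m}^TH(\gamma_t)\,dt\ge0$, that is $S(T)\le S(T_m)$, for all $T\ge T_m$. Now deform the given arc linearly to $\gamma_{T_m}$. Then replace it by $\gamma_T$ with $T$ increasing, translating the rest of the loop in time.
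\end{proof}

\begin{proposition}\label{prop:long}
For $\mu\notin\cO$ the function $\ell$ is unbounded on $\cU_\mu(b_\infty(\mu))$.
\end{proposition}

\begin{proof}
Write $\cU$ for this set, and suppose that $\ell$ is bounded on it. Then $\cU$ is tame by Lemma~\ref{lem:tame}. Call a sequence in $\cU$ \emph{escaping} if its norms tend to infinity. Such sequences exist by Corollary~\ref{cor:levels}(i). By Corollary~\ref{cor:levels}(ii),
\begin{equation}\label{eq:escape}
A\to b_\infty(\mu)\quad\text{along every escaping sequence.}
\end{equation}
So the action of an escaping sequence cannot be lowered by a fixed amount along descending segments of bounded length. It follows that $A'\to0$ along the sequence. By Lemma~\ref{lem:split} it also follows that every chain which is the limit of an escaping sequence consists of connections of index $0$. By Lemmas~\ref{lem:conj} and \ref{lem:family}(ii), none of these connections is flat.

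Among all such chains choose one, $k_1,\dots,k_N$, with $N$ minimal, and let $q_n$ be an escaping sequence which converges to it. Since $\|q_n\|\to\infty$, some intermediate equilibrium $e=e_j$ differs from $e_0$. Take $r$ from Lemma~\ref{lem:barrier}. Fix $R$ so large that the tails $k_j|_{[R,\infty)}$ and $k_{j+1}|_{(-\infty,-R]}$ are within $r/4$ of $e$ in $H^1$, and that the lemma applies to $p_0=k_j(R)$ and $p_0'=k_{j+1}(-R)$. This gives $\delta$ and $T_m$. For small $\eta>0$ let
\[
\cV=\{q:\ \|q-k_{\mathbf t}\|_{H^1}<\eta\ \text{ for some $\mathbf t$ with all gaps greater than }1/\eta\}.
\]
This set is open. It contains $q_n$ for large $n$, and it does not contain $e_0$. For $q\in\cV$, the vector $\mathbf t$ is determined up to an error which tends to zero with $\eta$.

Join $q_n$ to $e_0$ by a path in $\cU$, and let $\tilde q_n$ be the first point of this path outside $\cV$. Before that point we can follow the gap $t_{j+1}-t_j$ along the path, with only small jumps. Suppose that, for some $m$, it comes within such a jump of $T_m+2R$, at a loop $q$. If $\eta$ was chosen small enough, Lemma~\ref{lem:barrier} applies to $q$. It gives an escaping sequence with action at most $A(q)<b_\infty(\mu)$, contrary to \eqref{eq:escape}. The gap tends to infinity for $q_n$. So, for each $m$, it stays above $T_m$ on this part of the path once $n$ is large. Hence $\tilde q_n$ is escaping.

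A subsequence of $\tilde q_n$ therefore converges to a chain, with $N'\ge N$ connections. Every connection reaches a fixed positive distance from $\cE$. But $\tilde q_n$ is within $2\eta$ of some $k_{\mathbf t}$, so it reaches that distance only within a bounded time of $t_1,\dots,t_N$. Thus $N'=N$, all gaps tend to infinity, and the $i$-th connection of the new chain is uniformly within $O(\eta)$ of a translate of $k_i$. Since $k_i$ is not flat and $\eta$ is small, the two agree up to translation. So $\tilde q_n$ converges to the original chain, and $\tilde q_n\in\cV$ for large $n$. This contradicts the choice of $\tilde q_n$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{theorem}\label{thm:precise}
The set $\cO=\cT\cup\cD$ of Definition~\ref{def:O} is open and dense in $\Lambda$. For $\mu\in\cT$ there are infinitely many collision free orbits homoclinic to $L_4$ which are transverse in the level $C=3$. For $\mu\in\cD$ the regularized stable and unstable manifolds of $L_4$ coincide, and all but finitely many of their orbits are collision free.
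\end{theorem}

\begin{proof}
The map $z=\frac12\cos\zeta$ is a local diffeomorphism outside $\pi\Z$, and $J=1$ at $e_0$. So distinct collision free orbits homoclinic to $e_0$ project to distinct orbits homoclinic to $L_4$, and transversality is preserved. In view of Proposition~\ref{prop:open}, only density remains to be proved.

Suppose that a nontrivial compact interval $M\subset\Lambda$ is disjoint from $\cO$. Take $c_0,C_0$ from Lemma~\ref{lem:levels} and $\kappa$ from Proposition~\ref{prop:concave}. Let $\bar\mu$ be the midpoint of $M$, and put
\[
P(\mu)=K(\mu-\bar\mu)^2,
\]
with $K$ so large that $P>C_0$ at both endpoints of $M$. By Corollary~\ref{cor:levels}(i), the function $b_\infty+P$ attains its minimum on $M$, say at $\mu_0$. This minimum is at most $b_\infty(\bar\mu)\le C_0$.

By Proposition~\ref{prop:long} there are $b_0<b_\infty(\mu_0)$ and $q\in\cU_{\mu_0}(b_0)$ with $\kappa\ell(q)>2K$. Put
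\[
b(\mu)=b_0+P(\mu_0)-P(\mu),\qquad \hat b(\mu)=\max\{b(\mu),c_0/2\}.
\]
By the choice of $\mu_0$ we have $\hat b<b_\infty$ on $M$. At both endpoints of $M$ we have $b<0$.

Let $q_\mu$ be the family of Proposition~\ref{prop:concave}. The function $A_\mu(q_\mu)+P(\mu)$ is concave on $M$. So it does not increase as $\mu$ moves from $\mu_0$ to one of the endpoints, which we call $\mu_1$. On the segment between $\mu_0$ and $\mu_1$ we get
\[
A_\mu(q_\mu)<b(\mu)\le\hat b(\mu).
\]
Consider the set of $\mu$ in this segment for which $q_\mu\in\cU_\mu(\hat b(\mu))$. It contains $\mu_0$. It is open because paths are compact, and it is closed by Corollary~\ref{cor:levels}(iii). So it contains $\mu_1$, which means that $q_{\mu_1}\in\cU_{\mu_1}(c_0/2)$. By Lemma~\ref{lem:levels}, $A_{\mu_1}(q_{\mu_1})\ge0$. But $A_{\mu_1}(q_{\mu_1})<b(\mu_1)<0$. This contradiction proves that $\cO$ is dense.
\end{proof}

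Theorems~\ref{thm:1} and \ref{thm:2} follow, the statement about $L_5$ by the symmetry $z(t)\mapsto\bar z(-t)$.

\appendix
\section{Proof of Lemma~\ref{lem:split}}\label{app}

Fix a small $r_0>0$. The curves $q_n$ are uniformly bounded and uniformly H\"older continuous. So each time at which $d(q_n)\ge r_0$ contributes a fixed amount to $E(q_n)$, and these times are covered by a bounded number of unit intervals. Passing to a subsequence, we group them into $N$ clusters of bounded diameter. In the $j$-th cluster we choose a time $t_{n,j}$ with $d(q_n(t_{n,j}))\ge r_0$, in such a way that $t_{n,j+1}-t_{n,j}\to\infty$.

Along a further subsequence, the translates $q_n(\cdot+t_{n,j})$ converge locally uniformly, and weakly in $H^1_{\rm loc}$, to a curve $k_j$. Since $A'_\mu(q_n)\to0$, this curve solves \eqref{eq:ode}. Testing $A'_\mu(q_n)$ against a cutoff of the difference shows that the convergence is strong in $H^1_{\rm loc}$. As $E(k_j)<\infty$ and $d(k_j(0))\ge r_0$, the solution $k_j$ is a connection.

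Between two consecutive clusters, $q_n$ stays within $r_0$ of a single equilibrium $e$. This is the end of $k_j$ and the beginning of $k_{j+1}$. Before the first cluster and after the last, the equilibrium is $e_0$. Put $\xi=q_n-e$. Let $\chi$ be a cutoff which equals $1$ on $[t_{n,j}+R,\,t_{n,j+1}-R]$ and vanishes at distance more than $1$ from this interval, with the obvious change on the two half lines. For small $r_0$, the formula for $A_\mu'$ and \eqref{eq:Q} give
\[
A'_\mu(q_n)(\chi^2\xi)\ge c\|\chi\xi\|_{H^1}^2-C\int\chi'^2|\xi|^2dt .
\]
The left side tends to zero. The last integral tends to zero as $n\to\infty$ and then $R\to\infty$. Hence $\|\chi\xi\|_{H^1}$ tends to zero in the same order of limits, and $q_n$ converges to the chain.

Finally, negative subspaces for the forms $Q_{k_j}$ may be taken to consist of compactly supported functions. Let $E_n$ be an $m$-dimensional subspace of the sum of their translates by $t_{n,j}$. For large $n$ the supports belonging to different $j$ are disjoint, so $A_\mu''(q_n)$ is uniformly negative definite on $E_n$. The bound on the third derivative in Lemma~\ref{lem:tame} extends this to a ball of fixed radius. \qed

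\end{document}
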